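# The Normal Distribution in Every Family of Curves with at Least 2g − 1 Moduli

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

The number of rational points on a smooth projective curve $X$ of genus $g$ over $\mathbb F_q$ can be written
$$|X(\mathbb F_q)|=q+1-T(X).$$
Suppose that $X$ is chosen at random among all curves of genus $g$, or among the hyperelliptic ones. As $q\to\infty$, the law of $T/\sqrt q$ tends to the law $\mu_g$ of the trace of a random $2g\times 2g$ unitary symplectic matrix. Larsen [16] proves this in odd characteristic, and shows that $\mu_g$ tends to the normal distribution $\mu=(2\pi)^{-1/2}e^{-x^2/2}\,dx$ as $g\to\infty$.

The naive explanation is that $T$ is a sum of many nearly independent local terms. This explanation hardly refers to the family, so one may ask how many algebraic conditions can be imposed on $X$ before the normal law fails. By a *family* we mean a smooth proper curve with geometrically connected fibres, over a geometrically integral variety $S$ defined over a finite field. Its *number of moduli* is the dimension of the image of $S$ in $\mathcal M_g$. Our main result is the following.

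*In every characteristic and every genus $g\ge2$, each family with at least $2g-1$ moduli has geometric monodromy group $\mathrm{Sp}_{2g}$ and Sato-Tate measure $\mu_g$. The normal law therefore holds along every sequence of such families with $g\to\infty$. In every characteristic, it fails for a sequence of families with $2g-2$ moduli.*

Thus any $g-2$ conditions may be imposed, and this number is optimal. The same theorem holds in codimension at most $g-2$ in the moduli space $\mathcal A_g$ of principally polarized abelian varieties.

As in [16], we recognize the symplectic group by its invariants of degree four. An arbitrary family has no equations from which to compute a fourth moment, so we pass to crystalline cohomology, where an invariant can be differentiated. Frobenius forces an invariant to be compatible with the Hodge filtration modulo $p$, and its leading term is then annihilated by the Kodaira-Spencer map. This leaves a problem in multilinear algebra. No degeneration is needed, and the family need not be ordinary or lift to characteristic zero.

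The first section isolates the property of the Kodaira-Spencer map that we use, and proves it in codimension at most $g-2$. The second treats the multilinear algebra. The third determines the crystalline invariants; for $p=2$ this requires a computation modulo $4$. The fourth deduces the main theorem and shows that it is sharp.

Full symplectic monodromy was known for many particular families; see Katz and Sarnak [13, Ch. 10]. Achter and Pries [1] determine even the integral monodromy of the $p$-rank strata, including those of $p$-rank $0$ and $1$, which lie below our range. For arbitrary subvarieties of $\mathcal M_g$ in characteristic $p$, the closest result is that of Luo and Watanabe [17]. They treat codimension one for $g\ge3$ by degeneration, following Hain's theorem [10] over $\mathbb C$. Our threshold has antecedents over $\mathbb C$. Ciliberto, van der Geer and Teixidor i Bigas [4] showed that Jacobians with extra endomorphisms have at most $2g-2$ moduli, and codimension at most $g-2$ also occurs in the work of Mondello and Salvati Manni [19] on level covers.

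Differentiating a Hodge class is the method of the infinitesimal Noether-Lefschetz theorem [3]. Its crystalline form rests on Mazur's relation between Frobenius and the Hodge filtration [18], and was used for divisor classes by Ogus [20]. Comparisons of $\ell$-adic and $p$-adic monodromy, of which we need only a simple case, appear for instance in Pál [22].

## §1. Linear Systems of Symmetric Forms

**(1.1)** Let $k$ be an algebraically closed field and $E$ a vector space of dimension $g\ge2$. A *system* on $E$ is a finite-dimensional vector space $\Theta$ with a linear map $\Theta\to\operatorname{Hom}(E,E^*)$, such that
$$\tau(x,y):=(\tau x)(y)$$
is symmetric in $x,y$ for every $\tau\in\Theta$. The map need not be injective.

We call $x\in E$ *regular* if $\Theta x=E^*$ and some $\tau\in\Theta$ has kernel exactly $kx$. By symmetry, the image of such a $\tau$ is the hyperplane $x^\perp\subset E^*$. The system is *rich* if the regular vectors contain a dense open subset of $E$.

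*Proposition* **(1.2)** *Let $(x,y)\mapsto xy$ be a symmetric bilinear map from $E\times E$ to a finite-dimensional space $Q$, with $xy\ne0$ whenever $x,y\neq0$. Then every subspace $\Theta\subset Q^*$ of codimension at most $g-2$ is a rich system, where $\tau(x,y)=\tau(xy)$.*

**Proof.** Put $m=\dim\Theta$, and let $N\subset Q$ be the annihilator of $\Theta$. As in Hopf's lemma, multiplication defines a morphism $\mathbb P(E)\times\mathbb P(E)\to\mathbb P(Q)$. It is finite, because the pull-back of $\mathcal O(1)$ is ample. The preimage of $\mathbb P(N)$ therefore has dimension at most $g-3$, and is empty if $g=2$.

Let $P_j\subset\mathbb P(E)$ be the locus where $\Theta x$ has codimension $j$ in $E^*$. This means that $\{y:xy\in N\}$ has dimension $j$. Hence
$$\dim P_j\le g-2-j\qquad(j\ge1),$$
and $P_0$ is open and dense. Set
$$I_j=\{(\tau,[x])\in\Theta\times P_j:\tau x=0\}.$$
The fibres of $I_j\to P_j$ have dimension $m-g+j$. Thus $\dim I_j\le m-2$ for $j\ge1$, while $I_0$ is a vector bundle over $P_0$ of total dimension $m-1$.

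The images of the $I_j$ in $\Theta$ cover the cone $\det\tau=0$, which has dimension at least $m-1$. So $I_0\to\Theta$ has finite fibres over a dense open subset of the closure of its image. The fibre over $\tau$ is the open subset $\mathbb P(\ker\tau)\cap P_0$ of $\mathbb P(\ker\tau)$. Consequently $\ker\tau=kx$ for $(\tau,[x])$ in a dense open subset of $I_0$. This subset projects onto a dense open subset of $P_0$. ∎

*Lemma* **(1.3)** *Let $f(x,\xi_1,\dots,\xi_r)$ be a polynomial on $E\times(E^*)^r$, homogeneous of degree $d$ in $x$ and linear in each $\xi_i$. Suppose that, for $x$ in a dense open set, $f$ vanishes whenever some $\xi_i$ lies in $x^\perp$. If $d<r$, then $f=0$. If $d=r$, then $f$ is a constant multiple of $\xi_1(x)\cdots\xi_r(x)$.*

**Proof.** Since $g\ge2$, the $\xi_i(x)$ are pairwise non-proportional irreducible polynomials. Each divides $f$, because $f$ vanishes on a nonempty open subset of its zero locus. Now compare degrees. ∎

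## §2. An Infinitesimal Problem in Invariant Theory

In this section $\Theta$ is a rich system on $E$. The letters $x,y,z$ denote elements of $E$, and $\xi,\eta,\zeta$ denote elements of $E^*$.

**(2.1)** Give $H=E\oplus E^*$ the alternating form $\omega$ for which both summands are isotropic and $\omega(x,\xi)=\xi(x)$. Let $\tau\in\Theta$ act on $H$ by the given map on $E$ and by zero on $E^*$. A multilinear form $s$ on $H$ is *invariant* if
$$\sum_i s(h_1,\dots,\tau h_i,\dots,h_r)=0$$
for all $\tau$ and all $h_1,\dots,h_r$. It has *type $j$* if, on arguments taken from $E$ and $E^*$, it vanishes unless exactly $j$ of them come from $E^*$.

The form $\omega$ is invariant of type $1$. The quadrilinear forms
$$e_0=\omega(h_1,h_2)\,\omega(h_3,h_4),\qquad e_1=\omega(h_1,h_3)\,\omega(h_2,h_4)+\omega(h_1,h_4)\,\omega(h_2,h_3)\tag{2.1.1}$$
are invariant of type $2$, and are linearly independent.

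*Lemma* **(2.2)** *An invariant bilinear form $b$ of type $1$ is a multiple of $\omega$.*

**Proof.** Invariance says that $b(\tau x,y)+b(x,\tau y)=0$. Take $x$ regular and $\ker\tau=kx$. Then $b(x,\xi)=0$ for $\xi\in x^\perp$, so $b(x,\xi)=c\,\xi(x)$ by Lemma (1.3). After subtracting $c\omega$, we may assume that $b$ vanishes on $E\times E^*$. Then $b(\tau x,y)=0$ for all $\tau,x,y$. As $\Theta x=E^*$ for regular $x$, we get $b=0$. ∎

*Lemma* **(2.3)** *An invariant quadrilinear form $s$ of type $3$ or $4$ is zero.*

**Proof.** In type $4$, invariance gives $s(\tau x,\zeta,\eta,\xi)=0$, and $\tau x$ can be any element of $E^*$. In type $3$, it gives
$$s(\tau x,y,\eta,\xi)+s(x,\tau y,\eta,\xi)=0.$$
Taking $x$ regular and $\ker\tau=kx$, we see that $s(x,\zeta,\eta,\xi)=0$ for $\zeta\in x^\perp$. The same argument applies to $\eta$ and to $\xi$. By Lemma (1.3), $s(x,\zeta,\eta,\xi)$ is identically zero. The other positions of $x$ are treated in the same way. ∎

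*Lemma* **(2.4)** *Let $s$ be an invariant quadrilinear form of type $2$.*

*(a) There is a constant $c$ such that $s(x,x,\eta,\xi)=c\,\eta(x)\xi(x)$ and*
$$s(\tau x,x,z,\xi)+s(x,\tau x,z,\xi)=-c\,\tau(x,z)\,\xi(x).\tag{2.4.1}$$

*(b) If $s(x,y,\eta,\xi)$ is identically zero, then $s$ is a multiple of $e_0$.*

**Proof.** Invariance gives
$$s(\tau x,y,z,\xi)+s(x,\tau y,z,\xi)+s(x,y,\tau z,\xi)=0.\tag{2.4.2}$$
Take $y=x$ regular and $\ker\tau=kx$. Then $s(x,x,\eta,\xi)=0$ for $\eta\in x^\perp$, and likewise for $\xi\in x^\perp$. Lemma (1.3) gives the first formula of (a). Substituting it in (2.4.2), with $y=x$ and $\tau$ arbitrary, gives the second.

Under the hypothesis of (b), equation (2.4.2) says that the bilinear form $s(\cdot,\cdot,z,\xi)$, which has type $1$, is invariant. The same is true of $s(\cdot,\cdot,\xi,z)$. By Lemma (2.2), there is a bilinear form $b$ of type $1$ such that
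$$s(\cdot,\cdot,z,\xi)=b(z,\xi)\,\omega,\qquad s(\cdot,\cdot,\xi,z)=b(\xi,z)\,\omega.$$
Invariance at $(x,\xi,y,z)$ now reads
$$s(\tau x,\xi,y,z)+\xi(x)\bigl(b(\tau y,z)+b(y,\tau z)\bigr)=0.\tag{2.4.3}$$
If $x$ is regular and $\xi\in x^\perp$, it follows that $s(\eta,\xi,y,z)=0$ for all $\eta,y,z$. Such $\xi$ span $E^*$ as $x$ varies, so $s(\eta,\xi,y,z)$ is identically zero. Then (2.4.3) shows that $b$ is invariant, hence a multiple of $\omega$. This determines all components of $s$ and proves (b). ∎

## §3. Crystalline Tate Forms

**(3.1)** Let $k=\overline{\mathbb F}_p$ and $W=W(k)$. Let $S=\operatorname{Spec}R_0$ be smooth and connected over $k$, and let $A/S$ be a principally polarized abelian scheme of relative dimension $g\ge2$. Choose a $p$-adically complete flat $W$-algebra $R$ lifting $R_0$, and a lift $\sigma$ of Frobenius compatible with that of $W$.

We recall the structure given by crystalline Dieudonné theory [2]. The first crystalline cohomology of $A$, evaluated on $R$, is a projective $R$-module $M$ of rank $2g$. It carries a connection $\nabla$, a $\sigma$-linear map $F$ compatible with $\nabla$, and a horizontal perfect alternating form $\omega$ satisfying
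$$\omega(Fu,Fv)=p\,\sigma(\omega(u,v)).$$
The reduction $\overline M=M/pM$ is $H^1_{\rm dR}(A/S)$ with its Gauss-Manin connection. The sections $Fu$ are horizontal modulo $p$. The Hodge bundle $\mathcal E\subset\overline M$ is a Lagrangian subbundle killed by $F$.

A closed point $P$ of $S$ has a unique $\sigma$-equivariant lift $R\to W$. The resulting $W$-module $M_P$ is the Dieudonné module of $A_P$, and $E=\mathcal E_P$ is the kernel of $F$ on $\overline M_P$. We identify $\overline M_P/E$ with $E^*$ by $u\mapsto\omega(\cdot,u)$. Differentiation along a tangent vector at $P$ induces a map $\tau:E\to E^*$, which is symmetric because $\omega$ is horizontal. The tangent space thus becomes a system on $E$, the *Kodaira-Spencer system*.

For the rest of this section we assume that this system is rich at every closed point.

*Lemma* **(3.2)** *On a dense open subset of $S$, the fibres of $A$ have $p$-rank at least $2$.*

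**Proof.** For $1\le j\le2g$, let $D_j\subset\overline M$ be the submodule generated by $F^j\overline M$. It is stable under $\nabla$. Let $P$ lie in the dense open set on which all $D_j$ and $D_j+\mathcal E$ are subbundles. Then $D_j\cap\mathcal E$ is a subbundle near $P$, with fibre $F^j\overline M_P\cap E$.

Write $\overline M_P=M'\oplus M''$, with $F$ bijective on $M'$ and nilpotent on $M''$. The $p$-rank is $\dim M'$; suppose that it is at most $1$. Then $\dim M''>g$, so $FM''\ne0$. Take the largest $j$ with $F^jM''\ne0$, and choose
$$0\ne w\in F^jM''\subset E.$$
Since $w$ extends locally to a section of $D_j\cap\mathcal E$, the space $\Theta w$ lies in the image of $F^j\overline M_P$ in $E^*$. This is the image of $M'$, so $\Theta w\subset k\xi$ for some $\xi\ne0$.

Choose a regular $x\notin kw$ with $\xi(x)\ne0$, and choose $\tau$ with kernel $kx$. Then $\tau w\in k\xi\cap x^\perp=0$, a contradiction. ∎

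We shrink $S$ so that every fibre has $p$-rank at least $2$.

**(3.3)** A *Tate form* is a horizontal $R$-multilinear map $s:M^4\to R$ such that
$$s(Fu_1,Fu_2,Fu_3,Fu_4)=p^2\sigma\bigl(s(u_1,u_2,u_3,u_4)\bigr).$$
These form a $\mathbb Z_p$-module $\Lambda$, which contains the forms $e_0,e_1$ defined by (2.1.1). If the reduction $\bar s$ of $s\in\Lambda$ modulo $p$ is zero, then $s\in p\Lambda$.

Let $M_1\subset M$ be the preimage of $\mathcal E$. We have $FM_1\subset pM$. Also $\sigma^{-1}(p^iR)=p^iR$, since $R$ is flat and $R_0$ is reduced. So for $s\in\Lambda$,
$$s(u_1,u_2,u_3,u_4)\in\begin{cases}pR&\text{if three of the }u_i\text{ lie in }M_1,\\ p^2R&\text{if all four lie in }M_1.\end{cases}\tag{3.3.1}$$

Suppose that $\bar s$ vanishes whenever $i+1$ arguments lie in $\mathcal E$. At each closed point it then induces a form of type $4-i$ on $E\oplus E^*$, by lifting the arguments from $E^*$ arbitrarily to $\overline M_P$. This form is invariant. To see this, differentiate the vanishing identity; the only terms that survive are those in which one of the $i+1$ arguments from $\mathcal E$ is differentiated.

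By (3.3.1), this construction always applies with $i=2$. We call the resulting invariant form of type $2$ the *symbol* $[s]$.

*Lemma* **(3.4)** *Let $s\in\Lambda$. If $[s]$ is a linear combination of $e_0$ and $e_1$ at every closed point, then $s\in\mathbb Z_pe_0+\mathbb Z_pe_1+p\Lambda$.*

**Proof.** Since $e_0,e_1$ are everywhere independent, we have $[s]=a_0e_0+a_1e_1$ with $a_0,a_1\in R_0$. At a closed point $P$, the summands of slopes $0$ and $1$ of $M_P$ have rank at least $2$, and $\omega$ pairs them perfectly. We can therefore choose $x_1,x_2,u_1,u_2\in M_P$ with
$$Fx_i=px_i,\qquad Fu_i=u_i,\qquad\omega(x_i,u_j)=\delta_{ij}.$$
The elements $s(x_1,u_1,x_2,u_2)$ and $s(x_1,x_2,u_1,u_2)$ of $W$ are fixed by $\sigma$. They reduce to $a_0(P)$ and $a_1(P)$. Thus $a_0,a_1$ take all their values in $\mathbb F_p$, and so are constant.

Subtracting an integral combination of $e_0,e_1$, we may assume that $[s]=0$ everywhere. Then $\bar s$ vanishes when two arguments lie in $\mathcal E$, and induces an invariant form of type $3$ at each point. These forms are zero by Lemma (2.3). So $\bar s$ induces invariant forms of type $4$, which are also zero. Hence $\bar s=0$. ∎

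We call a quadrilinear form *bisymmetric* if it is symmetric in its first two arguments and also in its last two. The form $e_1$ is an example.

*Lemma* **(3.5)** *Let $s\in\Lambda$ be bisymmetric. At every closed point there is $\gamma\in k$ such that*
$$[s](x,y,\eta,\xi)=\gamma\,e_1(x,y,\eta,\xi)\qquad(x,y\in E,\ \ \eta,\xi\in E^*).$$

**Proof.** By Lemma (2.4)(a), $[s](x,x,\eta,\xi)=c\,\eta(x)\xi(x)$. If $p$ is odd, polarization gives the result with $\gamma=c/2$.

Let $p=2$. The left side of (2.4.1) vanishes by symmetry, so $c=0$ at every point. Hence $s(x,x,u,v)\in2R$ for all $x\in M_1$ and $u,v\in M$. We may therefore define a symmetric bilinear form on $\overline M$ by
$$t_x(u,v)=\tfrac12s(x,x,u,v)\bmod 2.$$
Adding an element of $2M$ to $x$ changes $s(x,x,u,v)$ by an element of $4R$. So $t_x$ is defined for $x\in\mathcal E$, and
$$t_{ax}=a^2t_x,\qquad t_{x+y}=t_x+t_y+\bar s(x,y,\cdot,\cdot).\tag{3.5.1}$$
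In particular, its value at a point depends only on the value of $x$ there. By (3.3.1), $t_x$ vanishes on $\mathcal E\times\mathcal E$.

Let $\partial$ be a vector field on $S$, and write $u'=\nabla_\partial u$. Lift $\partial$ to $R$, differentiate $s(x,x,u,v)$, and divide by $2$. This gives
$$\partial\bigl(t_x(u,v)\bigr)=t_x(u',v)+t_x(u,v')+\bar s(x',x,u,v).\tag{3.5.2}$$
For $y,z\in\mathcal E$, it follows from (3.3.1) that $t_x(y',z)+t_x(y,z')=0$. So at each point $t_x$ induces an invariant form of type $1$. By Lemma (2.2), there is a function $\beta_x\in R_0$ such that
$$r_x:=t_x-\beta_x\omega$$
vanishes whenever one argument lies in $\mathcal E$. As $p=2$, the form $r_x$ is symmetric.

By (3.5.1) and (3.3.1), we have $\beta_{ax}=a^2\beta_x$ and $\beta_{x+y}=\beta_x+\beta_y$. At each closed point, $r_x(\eta,\xi)$ is therefore a quadratic form in $x\in E$, with
$$(r_{x+y}-r_x-r_y)(\eta,\xi)=[s](x,y,\eta,\xi).\tag{3.5.3}$$

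Now differentiate the identity $r_x(y,v)=0$, for $y\in\mathcal E$, using (3.5.2). At a closed point $P$ where $\partial$ has value $\tau$, we obtain
$$r_x(\tau y,\xi)+[s](\tau x,x,y,\xi)=(\partial\beta_x)(P)\,\xi(y).$$
Choose the section $x$ to have a given regular value at $P$, and choose $\partial$ so that $\ker\tau=kx$. The second term on the left is then zero. Putting $y=x$ shows that $(\partial\beta_x)(P)=0$. Letting $y$ vary, we get $r_x(\eta,\xi)=0$ for $\eta\in x^\perp$, and by symmetry also for $\xi\in x^\perp$.

Lemma (1.3) gives $r_x(\eta,\xi)=\gamma\,\eta(x)\xi(x)$, and (3.5.3) completes the proof. ∎

*Proposition* **(3.6)** *Every bisymmetric Tate form is a $\mathbb Z_p$-multiple of $e_1$.*

**Proof.** Let $s$ be such a form. Apply Lemma (2.4)(b) to $[s]-\gamma e_1$, with $\gamma$ as in Lemma (3.5). This shows that $[s]$ is everywhere a combination of $e_0$ and $e_1$. By Lemma (3.4),
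$$s=a_0e_0+a_1e_1+ps_1,\qquad a_0,a_1\in\mathbb Z_p,\quad s_1\in\Lambda.$$
Let $s_1^*$ be obtained from $s_1$ by exchanging the first two arguments. The symmetry of $s$ gives
$$2a_0e_0=p(s_1^*-s_1).$$

If $p$ is odd, it follows that $p\mid a_0$. If $p=2$, then $s_1^*-s_1=a_0e_0$, and (2.4.1) for $[s_1]$ becomes
$$\bar a_0\,\tau(x,x)\,\xi(z)=c\,\tau(x,z)\,\xi(x).$$
Choose $x$ regular, $\tau$ with $\tau(x,x)\ne0$, and $\xi,z$ with $\xi(x)=0\ne\xi(z)$. Again $p\mid a_0$.

In both cases $(s-a_1e_1)/p$ is a bisymmetric Tate form. We repeat the argument and pass to the $p$-adic limit. ∎

## §4. Monodromy for Subvarieties of the Moduli Spaces

**(4.1)** Let $S$ be a geometrically integral variety over $\mathbb F_q$, and let $\pi:A\to S$ be a principally polarized abelian scheme of relative dimension $g\ge2$. For a family of curves we take the Jacobian. Fix $\ell\ne p$ and put $\mathcal V=R^1\pi_*\mathbb Q_\ell$. The geometric monodromy group $G\subset\mathrm{Sp}_{2g}$ is the Zariski closure of the image of $\pi_1(S_k)$ acting on $\mathcal V$.

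Suppose that $S$ is smooth of dimension $d$. We use the following three facts.

(i) The Lie algebra of $G$ is semisimple [6, 1.3.9, 3.4.1 (iii)].

(ii) The $F$-isocrystal given by the first crystalline cohomology of $A/S$ comes from an overconvergent $F$-isocrystal $\mathcal V^\dagger$ [7, Théorème 7]. At closed points, Frobenius has the same characteristic polynomials on $\mathcal V^\dagger$ as on $\mathcal V$ [12]. They have integer coefficients and are pure of weight $1$.

(iii) Let $\mathcal G$ be a lisse sheaf or an overconvergent $F$-isocrystal on $S$, pure of weight $0$, with rational characteristic polynomials. Using étale or rigid cohomology respectively, we have
$$L(\mathcal G,t)=\prod_{i=0}^{2d}\det\bigl(1-t\,\mathrm{Frob}_q\mid H^i_c(\mathcal G)\bigr)^{(-1)^{i+1}}.$$
The space $H^i_c(\mathcal G)$ is finite-dimensional with weights at most $i$, and $H^{2d}_c(\mathcal G)$ is dual to $H^0(\mathcal G^\vee)(d)$. Here étale cohomology is that of $S_k$. See [6] for sheaves, and [8], [14], [15] for isocrystals.

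It follows from (iii) that, for self-dual $\mathcal G$, the order of the pole of $L(\mathcal G,t)$ at $t=q^{-d}$ is the algebraic multiplicity of $1$ as an eigenvalue of $\mathrm{Frob}_q$ on $H^0(\mathcal G)$.

*Theorem* **(4.2)** *If $S$ is smooth and the Kodaira-Spencer system is rich at every point of $S(k)$, then $G=\mathrm{Sp}_{2g}$.*

**Proof.** Suppose that $\mathfrak g=\operatorname{Lie}G$ is not $\mathfrak{sp}_{2g}$. We may enlarge $\mathbb F_q$, pass to a finite étale cover, and shrink $S$ to be affine. None of these operations changes $\mathfrak g$ or the hypothesis. Put
$$\mathcal G=\operatorname{Sym}^2\mathcal V\otimes\operatorname{Sym}^2\mathcal V\,(2)\cong\operatorname{End}\bigl(\mathfrak{sp}(\mathcal V)\bigr).$$
This sheaf is self-dual and pure of weight $0$.

We may assume that the arithmetic fundamental group has two independent invariants in $\mathcal G$. Indeed, it normalizes $\mathfrak g$, and the trace form is nondegenerate on $\mathfrak g$ by (i). If $\mathfrak g\ne0$, take the identity and the orthogonal projection onto $\mathfrak g$. If $\mathfrak g=0$, pass to a cover on which $G$ is trivial. The arithmetic action on $\mathfrak{sp}(\mathcal V)$ is then topologically generated by one automorphism, whose commutant has dimension at least $2$.

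Thus $L(\mathcal G,t)$ has a pole of order at least $2$ at $q^{-d}$. Form $\mathcal G^\dagger$ from $\mathcal V^\dagger$ by the same tensor construction. It has the same $L$-function by (ii). Hence $1$ is an eigenvalue of $\mathrm{Frob}_q$ on $H^0(\mathcal G^\dagger)$ with multiplicity at least $2$.

The operator $\mathrm{Frob}_q$ is a power of the $\sigma$-linear Frobenius of $H^0(\mathcal G^\dagger)$. The slope zero part of this space therefore has dimension at least $2$. By the Dieudonné-Manin theorem, after extending scalars to $W[1/p]$ it contains two independent vectors fixed by the $\sigma$-linear Frobenius.

Evaluate these on a lift $R$ of $S_k$, use self-duality to regard them as forms on $M[1/p]$, and clear denominators. We obtain two independent bisymmetric Tate forms, contradicting Proposition (3.6). ∎

*Theorem* **(4.3)** *Let $S$ be a geometrically integral variety over a finite field, and let $g\ge2$. Suppose given either*

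*(a) a family of curves of genus $g$ over $S$ with at least $2g-1$ moduli, or*

*(b) a principally polarized abelian scheme over $S$ whose image in $\mathcal A_g$ has codimension at most $g-2$.*

*Then the geometric monodromy group is $\mathrm{Sp}_{2g}$ for every $\ell\ne p$.*

**Proof.** Let $Z$ be the reduced closure of the image of $S$ in the smooth Deligne-Mumford stack $\mathcal M_g$ or $\mathcal A_g$. In both cases it has codimension at most $g-2$. As the ground field is perfect, $Z$ is generically smooth. After a finite extension of that field, choose a smooth geometrically connected variety $S'$ étale over $Z$. Each tangent space $\Theta$ of $S'_k$ is a subspace of codimension at most $g-2$ in the tangent space $Q^*$ of the moduli stack.

For a curve $X$, we have $E=H^0(X,\Omega_X)$ and $Q=H^0(X,\Omega_X^{\otimes2})$. For an abelian variety, $Q=\operatorname{Sym}^2E$. In both cases the Kodaira-Spencer form is $\tau(x,y)=\tau(xy)$, up to a sign convention; see [21] and [9, III.9]. Neither product has zero divisors. By Proposition (1.2) and Theorem (4.2), the monodromy group over $S'$ is $\mathrm{Sp}_{2g}$.

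Over $k$, let $S''$ be a connected component of $S^{\rm sm}\times_ZS'$. It is smooth and dominates $S'$, so its fundamental group has image of finite index in that of $S'_k$. Since $\mathrm{Sp}_{2g}$ is connected, it is also the monodromy group over $S''$. This group is contained in the monodromy group over $S$. ∎

For a family $X\to S$ over $\mathbb F_q$, let $\mu_{S,n}$ be the law of $T(X_P)/q^{n/2}$, where $P$ is uniform in $S(\mathbb F_{q^n})$. It is defined for all large $n$.

*Corollary* **(4.4)** *If a family of genus $g\geq 2$ has at least $2g-1$ moduli, then $\mu_{S,n}\to\mu_g$ weakly as $n\to\infty$. For any sequence of such families $S_g$, over any finite fields,*
$$\lim_{g\to\infty}\ \lim_{n\to\infty}\mu_{S_g,n}=\frac1{\sqrt{2\pi}}\,e^{-x^2/2}\,dx.$$

**Proof.** By the Lang-Weil estimates we may replace $S$ by its smooth locus. The normalized Frobenius elements lie in $\mathrm{Sp}_{2g}$, which is the geometric monodromy group by Theorem (4.3). By Deligne's equidistribution theorem [13, 9.2.6], their conjugacy classes become equidistributed in the compact symplectic group. Taking traces gives the first assertion. The second follows from the convergence $\mu_g\to\mu$ of [16]. ∎

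The rate of the outer limit is independent of the families. By [5, Theorem 1.4], the densities of $\mu_g$ and $\mu$ differ in $L^1$ by at most $5(\log2g)^{1/4}/\sqrt{(2g)!}$ for $g\ge124$. No such uniformity is possible in the inner limit, since any finite set of points may be removed from $S$.

*Proposition* **(4.5)** *For every prime $p$ there are families $S_g$ over $\mathbb F_p$, one for each genus $g\ge3$, with $2g-2$ moduli and the following property. If $\nu_g$ is any weak limit point of $\mu_{S_g,n}$ as $n\to\infty$, then no subsequence of $(\nu_g)$ converges to $\mu$.*

**Proof.** Let $Y\to B$ be a non-isotrivial elliptic curve over a smooth geometrically connected curve $B/\mathbb F_p$. Let $O$ be its origin, and put $\mathcal L=\mathcal O((g-1)O)$. Pairs $(a,b)$ of sections of $\mathcal L$ and $\mathcal L^2$ on the fibres form a vector bundle of rank $3g-3$ over $B$. Let $S_g$ be the open subset on which the double cover
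$$X:\quad y^2+ay=b$$
is smooth. Since $h^0(\mathcal O_X)=1$ and $\chi(\mathcal O_X)=1-g$, these covers are connected of genus $g$. In particular they are separable.

The set $S_g$ meets every geometric fibre over $B$. For odd $p$, take $a=0$ and $b$ with simple zeros. For $p=2$, take $a$ with simple zeros and $b=ac$, where $c$ is a section of $\mathcal L$ having no zero in common with $a$.

A curve of genus $g$ has finitely many involutions. An involution arising above determines the quotient and $\mathcal L$. It therefore determines, up to finitely many choices, the origin, the point of $B$, and the identification of the quotient with a fibre of $Y$. The pair $(a,b)$ is then determined up to the substitutions $y\mapsto\lambda y+c$, which depend on $g$ parameters. As $\dim S_g=3g-2$, there are at least $2g-2$ moduli. There are no more, by Theorem (4.3), because $H^1(Y)$ gives a proper nonzero subsheaf of $\mathcal V$.

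Let $q=p^n$. For odd $p$, fix a nonsquare $\delta\in\mathbb F_q$ and define $b^*$ by $a^2+4b^*=\delta(a^2+4b)$. For $p=2$, fix $\delta$ of absolute trace $1$ and put $b^*=b+\delta a^2$. Then $(a,b)\mapsto(a,b^*)$ permutes $S_g(\mathbb F_q)$ and replaces $X$ by its quadratic twist $X^*$ over $Y$. Hence
$$T(X)+T(X^*)=2T(Y).$$

Each fibre of $S_g(\mathbb F_q)\to B(\mathbb F_q)$ has $(1+o(1))q^{3g-3}$ points, uniformly. By the Sato-Tate theorem for $Y/B$ [6, §3.5], the variable $T(Y)/\sqrt q\in[-2,2]$ has mean square tending to $1$. Passing to a limit, we obtain random variables $U,U^*$, each of law $\nu_g$, with
$$|U+U^*|\le4,\qquad\mathbb E\,(U+U^*)^2=4.\tag{4.5.1}$$

If a subsequence of $(\nu_g)$ tended to $\mu$, tightness would give standard normal variables $U,U^*$ satisfying (4.5.1). Then $\mathbb E\,(U-U^*)^2=2+2-4=0$. So $U=U^*$ and $|U|\le2$ almost surely, which is impossible. ∎

*Remark* **(4.6)** Part (b) of Theorem (4.3) is also sharp, since $\mathcal A_1\times\mathcal A_{g-1}$ has image of codimension $g-1$ in $\mathcal A_g$. We do not classify the families below these thresholds for which the normal law fails.

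*Remark* **(4.7)** Theorem (4.3) applies to every subvariety of codimension at most $g-2$ in $\mathcal M_{g,n}$ or in a level cover. It also applies to every component of the preimage in $\mathcal M_g$ of a Newton or Ekedahl-Oort stratum of codimension at most $g-2$ in $\mathcal A_g$.

The theorem remains true over any algebraically closed field. Indeed, one can spread out the smooth locus of the base and specialize to a finite field without changing the number of moduli, and geometric monodromy can only shrink under specialization [11, 8.18.2]. This extends the theorem of [17] from codimension $1$ to codimension $g-2$.
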